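\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\ab}{\mathrm{Z}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}

\begin{document}

\title[Quasipolynomial bounds in the Jamneshan--Tao conjecture]{Quasipolynomial bounds in the Jamneshan--Tao conjecture for groups of bounded rank at small primes}
\author{Claude}
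\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an inverse theorem for the Gowers $U^{k+1}$-norm, with nilsequences of degree $k$ and quasipolynomial bounds, for every finite abelian group whose $p$-rank is bounded for all primes $p$ up to a quasipolynomial threshold. This covers the groups of bounded rank, and also the groups of arbitrary rank whose order has no small prime factor.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}\hfill\\
In his proof of Szemer\'edi's theorem \cite{Gow}, Gowers measured the pseudorandomness of a function by the following norms, which have since become the basic objects of higher-order Fourier analysis.

\begin{defn}
For a finite abelian group $\ab$ and $f:\ab\to\mb{C}$, let $\Delta_hf(x)=f(x+h)\ol{f(x)}$. The \emph{$U^k$-norm} of $f$ is given by $\|f\|_{U^k}^{2^k}=\E_{x,h_1,\ldots,h_k\in\ab}\,\Delta_{h_1}\cdots\Delta_{h_k}f(x)$.
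\end{defn}

An inverse theorem states that if $f$ is 1-bounded\footnote{That is, $|f|\le 1$ everywhere. We write $\langle f,g\rangle=\E_xf(x)\ol{g(x)}$, $e(\theta)=\exp(2\pi i\theta)$ and $\Z_n=\Z/n\Z$. The \emph{height} of a reduced fraction $a/b$ is $\max(|a|,|b|)$.} and $\|f\|_{U^{k+1}}\ge\delta$, then $f$ correlates with a function of an explicit algebraic kind. For $k=1$ these functions are the characters. For larger $k$ one uses nilsequences. We define them with a single numerical parameter, which plays the role of the logarithm of the usual complexity (see Remark \ref{rem:malcev}).

\begin{defn}\label{def:nil}
Let $k\ge0$ and $D\ge2$. A \emph{filtered nilmanifold $G/\Gamma$ of degree $k$ and size at most $D$} consists of the following data.
\begin{enumerate}
\item A Lie bracket on $\R^d$, where $d\le D$, with rational structure constants of height at most $e^D$, and subspaces $\R^d=G_0=G_1\supseteq\cdots\supseteq G_{k+1}=\{0\}$, each spanned by a final segment of the standard basis, such that $[G_i,G_j]\subseteq G_{i+j}$. We write $G$ for $\R^d$ with the Baker--Campbell--Hausdorff product. This is a connected and simply-connected nilpotent Lie group with identity $0$.
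\item A subgroup $\Gamma\le G$ with $q\Z^d\subseteq\Gamma\subseteq q^{-1}\Z^d$ for some positive integer $q\le e^D$.
\end{enumerate}
A function $F:G/\Gamma\to\mb{C}$ is \emph{$L$-Lipschitz} if $|F(ax)-F(x)|\le L|a|$ for all $a\in G$ and $x\in G/\Gamma$, where $|a|$ is the Euclidean norm.\footnote{This is the Lipschitz condition for the right-invariant Riemannian metric that is Euclidean at $0$. We often regard $F$ as a right-$\Gamma$-invariant function on $G$.} A \emph{nilsequence of degree $k$ and size at most $D$} on a finitely generated abelian group $\ab$ is a function $F\circ\varphi$, where $\varphi:\ab\to G/\Gamma$ is a polynomial map (a nilspace morphism, see Section \ref{sec:prelims}) into such a nilmanifold, and $F$ is 1-bounded and $e^D$-Lipschitz.
\end{defn}

Inverse theorems for all $k$ were first proved for intervals of integers \cite{GTZ} and for $\mb{F}_p^n$ with $p$ fixed \cite{BTZ,TZ}. Nilspace theory \cite{ACS} led to a version for all finite abelian groups, with targets more general than nilmanifolds \cite{CS}, and to a version with nilsequences for families of groups of characteristic zero \cite{Sze}. Jamneshan and Tao conjectured that nilsequences of degree $k$ and size $O_{k,\delta}(1)$ suffice on every finite abelian group \cite[Conjecture 1.11]{JT}. Jamneshan, Shalom and Tao proved this for groups of bounded exponent \cite{JST}. Candela, Gonz\'alez-S\'anchez and Szegedy proved it for groups of bounded rank \cite{CGSrank}, and very recently for all groups \cite{CGSall}. These three theorems are qualitative. In particular, \cite{CGSrank} and \cite{CGSall} give no bound on the size of the nilsequence.

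Bounds valid for every $k$ are known in the two classical settings. In the integer setting, Manners obtained doubly exponential bounds \cite{Man}, and Leng, Sah and Sawhney obtained quasipolynomial bounds \cite{LSS} using Leng's equidistribution theory \cite{Leng}. Mili\'cevi\'c obtained quasipolynomial bounds on $\mb{F}_p^n$ for a fixed prime $p>k$ \cite{Mil}. On general groups there are quantitative results for the $U^3$-norm \cite{GTU3,JT} and, in terms of other obstructions, for the $U^4$-norm \cite{Mil4}.

\subsection{Main results}\hfill\\
For a prime $p$, the \emph{$p$-rank} $\rk_p(\ab)$ is the dimension of $\ab/p\ab$ over $\mb{F}_p$. The rank of $\ab$ equals $\max_p\rk_p(\ab)$. Our main theorem strengthens that of \cite{CGSrank} in two ways: all bounds are quasipolynomial, and the rank is restricted only at small primes.

\begin{theorem}\label{thm:main}
For every $k\ge1$ there is $C=C(k)$ such that the following holds. Let $R\ge1$, $\delta\in(0,\frac12]$ and
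\[
D=\big(R+\log(2/\delta)\big)^C.
\]
Let $\ab$ be a finite abelian group with $\rk_p(\ab)\le R$ for every prime $p\le e^D$, and let $f:\ab\to\mb{C}$ be 1-bounded with $\|f\|_{U^{k+1}}\ge\delta$. Then there is a nilsequence $\chi$ on $\ab$, of degree $k$ and size at most $D$, such that $|\langle f,\chi\rangle|\ge e^{-D}$.
\end{theorem}

There are finitely many nilmanifolds of degree $k$ and size at most $D$, so this contains the main theorem of \cite{CGSrank}. The bounds stay quasipolynomial when $R$ grows like a power of $\log(1/\delta)$. Taking $R=1$, we also get bounds that are independent of the rank whenever $|\ab|$ has no prime factor below $\exp(\log^{O_k(1)}(2/\delta))$. For instance, they hold on $\mb{F}_p^n$ uniformly in $n$ and in all $p$ above this threshold.

We can also allow a direct summand of bounded exponent and arbitrary rank. In that case the inverse problem reduces, at quasipolynomial cost, to the problem on this summand.

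\begin{theorem}\label{thm:exp}
For every $k\ge1$ there is $C=C(k)$ such that the following holds. Let $r,R\in\mb{N}$, $\delta\in(0,\frac12]$ and $D=(r+R+\log(2/\delta))^C$. Let $E,Y$ be finite abelian groups with $rE=\{0\}$ and $\rk_p(Y)\le R$ for every prime $p\le e^D$. If $f:E\times Y\to\mb{C}$ is 1-bounded and $\|f\|_{U^{k+1}}\ge\delta$, then there is a nilsequence $\chi$ on $Y$, of degree $k$ and size at most $D$, such that
\[
\big\|\E_{y\in Y}f(\cdot,y)\ol{\chi(y)}\big\|_{U^{k+1}(E)}\ge e^{-D}.
\]
\end{theorem}

By \cite{JST}, the function $f$ then has correlation $\Omega_{k,r,R,\delta}(1)$ with $e(Q(x))\chi(y)$ for some polynomial $Q:E\to\R/\Z$ of degree at most $k$. This product is a nilsequence of size $D^{O_k(1)}$. If $E=\mb{F}_p^n$ and $r=p>k$, then by \cite[Theorem 1]{Mil} the correlation can be taken to be at least $\exp(-D^{O_{k,p}(1)})$.

We do not obtain uniform bounds on all finite abelian groups. For example, the family $(\Z_{2^n})^n$, $n\to\infty$, is covered qualitatively by \cite{CGSall} but not by the theorems above.

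The proof of Theorem \ref{thm:main} has two main steps. It uses two results from \cite{LSS}, and it does not use \cite{CS}, \cite{CGSrank} or \cite{CGSall}.

The first step transfers a function on a group of rank $R$ to the integers by a Freiman isomorphism, applies the inverse theorem there, and makes the resulting nilsequence periodic. This settles the case of bounded rank. The periodization is a quantitative, multivariable form of a construction of Manners \cite{ManPer}. The semidirect product behind it also appears in \cite[Proposition C.2]{GTZ} and \cite[Section 4]{CGSrank}.

The second step, which is the main new ingredient, removes the dependence on the rank when all prime factors of the order are large. We apply the first step on random subgroups of rank $O_k(1)$, and we glue the resulting nilsequences together. Leng's theory shows that, after passing to a subquotient of the nilmanifold, many of the local polynomial maps agree \emph{exactly} on their overlaps. An agreement test for nilspace morphisms then produces a global polynomial map, with which we lower the degree of the local nilsequences.

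Section \ref{sec:prelims} fixes conventions and states the results that we quote. The two steps occupy Sections \ref{sec:periodic} and \ref{sec:glue}, and Section \ref{sec:proof} deduces Theorems \ref{thm:main} and \ref{thm:exp}.

\section{Background on nilmanifolds and nilspaces}\label{sec:prelims}

\noindent Implied constants may depend on $k$. Given a parameter $D\ge2$, a quantity is \emph{controlled} if it is at most $\exp(D^{O(1)})$, and \emph{substantial} if it is at least $\exp(-D^{O(1)})$. A nilmanifold or nilsequence is controlled if its size is $D^{O(1)}$.

A subspace has \emph{controlled height} if it has a rational basis whose entries have controlled height. In dimension $D^{O(1)}$, the number of such subspaces is controlled. By Cramer's rule, controlled height is preserved when we take kernels, images, intersections, complements or inverses a bounded number of times. A Lie subalgebra $J$ of $G$ is also a subgroup. If $J$ has controlled height, then we filter it by the subspaces $J\cap G_i$ and give it coordinates using a basis of controlled height adapted to this filtration. We treat quotients by ideals of controlled height in the same way.

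For $i\ge0$, let $\mc{P}_i=\mc{P}_i(n,G)$ be the space of maps $\R^n\to G$ of the form
\[
x\mapsto\sum_{\alpha\in\Z_{\ge0}^n}c_\alpha\binom{x}{\alpha},\qquad c_\alpha\in G_{|\alpha|+i}.
\]
Under the pointwise bracket we have $[\mc{P}_i,\mc{P}_j]\subseteq\mc{P}_{i+j}$, so each $\mc{P}_i$ is a group under the pointwise product. Partial derivatives and differences map $\mc{P}_i$ into $\mc{P}_{i+1}$. By Taylor expansion \cite[Lemma B.9]{GTZ}, the restrictions to $\Z^n$ of the elements of $\mc{P}_0$ are exactly the \emph{polynomial maps} $\Z^n\to G$ in the usual sense.

\begin{lemma}\label{lem:basic}
Let $G/\Gamma$ and $q$ be as in Definition \ref{def:nil}.
\begin{enumerate}
\item There is a controlled integer $q_0$ such that $q'\Z^d$ is a subgroup of $\Gamma$ for every multiple $q'$ of $q_0$.
\item We have $G=[0,q]^d\,\Gamma$. If $n\le D^{O(1)}$, then every polynomial map $\Z^n\to G$ is a product $c\lambda$ of polynomial maps, where the coefficients of $c$ have controlled norm and $\lambda(\Z^n)\subseteq\Gamma$. Both claims hold for any subgroup $\Gamma\supseteq q\Z^d$.
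\item A 1-bounded function $F$ on $G/\Gamma$ has controlled Lipschitz constant if and only if it has controlled Euclidean Lipschitz constant on the balls of controlled radius about $0\in\R^d$. In that case so does $x\mapsto F(cx)$, whenever $|c|$ is controlled.
\item A product of two controlled nilsequences of degree $k$ is a controlled nilsequence of degree $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The product $xy$ equals $x+y$ plus terms of degrees $2,\ldots,k$ whose coefficients have controlled height and a controlled common denominator. This gives (i).

Right multiplication by $te_i$ adds $t$ to the $i$-th coordinate and fixes the earlier ones. So we can move the coordinates into $[0,q]$ one at a time. The same argument applies to $\mc{P}_0$, with the basis vectors $\binom{x}{\alpha}e_i$ ordered by $i$. This gives (ii).

For (iii), the product has controlled derivatives on the balls in question, and by (ii) it suffices to test the Lipschitz condition for $|a|\le1$ and $x\in[0,q]^d$. For (iv), take the product nilmanifold and reorder its basis.
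\end{proof}

The proof of (ii) shows that $\Gamma\cap[0,q]^d$ generates $\Gamma$, whence the finiteness claimed after Theorem \ref{thm:main}.

For \emph{any} subgroup $\Sigma\le G$, discrete or not, the set $X=G/\Sigma$ is a $k$-step nilspace, whose cubes are the projections of the Host--Kra cubes of $G$ \cite[\S2.3]{Cand}. A map from an abelian group to $X$ is a \emph{morphism}, or polynomial map, if it sends each cube $(x+v\cdot h)_{v\in\{0,1\}^n}$ to a cube. We use the following facts from \cite[\S\S3.1--3.2]{Cand}.
\begin{itemize}
\item Each $(k+1)$-corner in $X$ has a unique completion, and a map into $X$ that preserves $(k+1)$-cubes is a morphism.
\item (Concatenation) If $(c_0,c_1)$ and $(c_1,c_2)$ are cubes, written as pairs of opposite faces, then so is $(c_0,c_2)$.
\item If two morphisms from an abelian group agree in the $(i-1)$-step factor of $X$, then in the $i$-step factor they differ by a polynomial of degree at most $i$ with values in an abelian group, the $i$-th structure group. For $i=k$ this group is $G_k/(G_k\cap\Sigma)$.
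\end{itemize}

\begin{lemma}\label{lem:lift}
A map $\varphi:\Z^n/L\to G/\Sigma$ is a morphism if and only if there is a polynomial map $g:\Z^n\to G$ with $\varphi(x+L)=g(x)\Sigma$ for all $x$. If $\varphi(0)=\Sigma$, then we can take $g(0)=0$.
\end{lemma}

\begin{proof}
Cubes in $\Z^n/L$ lift to $\Z^n$, which gives sufficiency. For necessity, we find $g$ modulo $G_k$ by induction on $k$, and we lift its coefficients to $G$. Then $\varphi$ and $g\Sigma$ differ by a polynomial $\sum_{|\alpha|\le k}c_\alpha\binom{x}{\alpha}$ with $c_\alpha\in G_k/(G_k\cap\Sigma)$. We lift these coefficients to $G_k$ and add the result to $g$. For the last claim, replace $g$ by $g\,g(0)^{-1}$.
\end{proof}

\begin{remark}\label{rem:malcev}
In \cite{Leng,LSS}, complexity is measured by Mal'cev bases, as in \cite{GTorb}. Suppose that $G/\Gamma$ has dimension at most $D$ and complexity at most $e^D$ in that sense. Then Mal'cev and exponential coordinates are related by polynomial maps of degree $O(1)$, with no constant term and with coefficients of controlled height. Moreover, on balls of controlled radius the associated metric is within a controlled factor of the Euclidean one (see \cite[Appendix B]{Leng}). So $G/\Gamma$ is controlled in our sense. Conversely, given $G/\Gamma$ as in Definition \ref{def:nil}, choose for each $i$ an element of $\Gamma\cap[0,q]^d\cap\mathrm{span}(e_i,\ldots,e_d)$ with least positive $i$-th coordinate. These elements form a Mal'cev basis of controlled complexity.
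\end{remark}

We now state the two quoted results in our coordinates.

\begin{theorem}[{\cite[Theorem 1.2]{LSS}}]\label{thm:LSS}
Let $f:\Z\to\mb{C}$ be 1-bounded and supported on an interval $I$. Suppose that $f$, viewed on $\Z_N$ with $N=2^{k+1}|I|$, has $U^{k+1}$-norm at least $e^{-D}$. Then $|\E_{x\in I}f(x)\ol{\chi(x)}|$ is substantial for some controlled nilsequence $\chi$ of degree $k$ on $\Z$.
\end{theorem}

A function $F$ on $G/\Gamma$ has \emph{vertical frequency} $\xi$, a linear functional on $G_k$, if $F(zx)=e(\xi(z))F(x)$ for all $z\in G_k$. The next result is Leng's equidistribution theorem \cite{Leng}, in the form given in \cite{LSS}, for the central subgroup $G_k$.

\begin{theorem}[{\cite[Corollary 5.5]{LSS}}]\label{thm:Leng}
Let $b=O(1)$. There is a controlled $Q$ with the following property. Let $G/\Gamma$ have degree $k$ and size at most $D$, and let $F:G/\Gamma\to\mb{C}$ be 1-bounded and $e^D$-Lipschitz, with a vertical frequency $\xi$ of height at most $e^D$. Let $N\ge Q$, and let $g:\Z^b\to G$ be a polynomial map with $|\E_{u\in[N]^b}F(g(u))|\ge e^{-D}$. Then $g$ is a product $\varepsilon j\gamma$ of polynomial maps such that
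\begin{enumerate}
\item $|\varepsilon(u)|\le Q$ and $|\varepsilon(u+e_i)-\varepsilon(u)|\le Q/N$ for all $u\in[N]^b$ and $i\le b$;
\item $j$ takes values in a subalgebra $J$ that has a basis of height at most $Q$ and satisfies $\xi(J\cap G_k)=\{0\}$;
\item $\gamma$ takes values in $s^{-1}\Z^d$ for some positive integer $s\le Q$.
\end{enumerate}
\end{theorem}

\section{Periodizing nilsequences}\label{sec:periodic}

\noindent The aim of this section is the following quantitative form of the theorem of \cite{CGSrank}.

\begin{theorem}\label{thm:rank}
Let $S$ be a finite abelian group of rank at most $D$, and let $f:S\to\mb{C}$ be 1-bounded with $\|f\|_{U^{k+1}}\ge e^{-D}$. Then $f$ has substantial correlation with a controlled nilsequence of degree $k$ on $S$.
\end{theorem}

We deduce this from a transfer principle. It involves an auxiliary finite abelian group $V$, needed in Section \ref{sec:proof}, on which the bounds do not depend. Throughout the section $k\ge1$ and $S=\Z_{n_1}\times\cdots\times\Z_{n_R}$.

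\begin{proposition}\label{prop:transfer}
Let $f:S\times V\to\mb{C}$ be 1-bounded with $\|f\|_{U^{k+1}}\ge\delta$. There is a 1-bounded function $f':\Z\times V\to\mb{C}$, supported on $[0,|S|)\times V$, with the following properties.
\begin{enumerate}
\item For every $N\ge|S|$, the function $f'$ viewed on $\Z_N\times V$ has $U^{k+1}$-norm at least $2^{-R}\delta|S|/N$.
\item Let $D\ge R$. If $|\sum f'\ol\chi|\ge e^{-D}|S||V|$ for a nilsequence $\chi$ on $\Z\times V$ of degree $k$ and size at most $D$, then $|\langle f,\chi'\rangle|\ge e^{-D}/2$ for a controlled nilsequence $\chi'$ of degree $k$ on $S\times V$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:rank} assuming Proposition \ref{prop:transfer}]
Take $V$ trivial. Apply (i) with $N=2^{k+1}|S|$, then Theorem \ref{thm:LSS}, and then (ii).
\end{proof}

The main ingredient in Proposition \ref{prop:transfer} is the next lemma. For $t\in\R^R$ we write $nt=(n_it_i)_i$ and $t/n=(t_i/n_i)_i$.

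\begin{lemma}\label{lem:periodize}
Let $R\le D$, let $\chi$ be a nilsequence of degree $k$ and size at most $D$ on $\Z^R\times V$, and let $\rho:\R^R\to[0,1]$ be $e^D$-Lipschitz and supported in $(-\frac14,\frac34)^R$. Then
\[
\chi'(x,y)=\sum_{\nu\in\Z^R}\rho(x/n+\nu)\,\chi(x+n\nu,y)
\]
is a controlled nilsequence of degree $k$ on $S\times V$.
\end{lemma}

\begin{proof}
Write $V=\Z^\ell/L$ and $\chi=F\circ g$, where $g:\Z^R\times\Z^\ell\to G$ is polynomial and $g\Gamma$ is $L$-periodic in the second variable. Let $\mc{P}_i=\mc{P}_i(R,G)$, and let $\wt H$ be $\R^R\times\mc{P}_0$ with the product
\[
(s,u)(s',u')=\big(s+s',\,u(\cdot+s')\,u'\big).
\]
Let $\wt\Lambda$ be the subgroup of pairs $(s,u)$ with $s\in\Z^R$ and $u(\Z^R)\subseteq\Gamma$, and let
\[
\wt F(s,u)=\sum_{\nu\in\Z^R}\rho(s+\nu)F(u(\nu)).
\]
This function is right-$\wt\Lambda$-invariant. It is 1-bounded, since at most one term is non-zero. Put $u_y(t)=g(nt,y)$ and
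\[
\wt h(x,y)=(0,u_y)(x/n,0)=\big(x/n,\;t\mapsto g(x+nt,y)\big).
\]
Then $\wt F\circ\wt h=\chi'$. Adding $n\nu$ to $x$, or an element of $L$ to $y$, multiplies $\wt h(x,y)$ on the right by an element of $\wt\Lambda$. So $\wt h\wt\Lambda$ is well defined on $S\times V$.

To obtain degree $k$, we pass to the subgroup $H=\R^R\times\mc{P}_1$. It is normal, being the kernel of the homomorphism $(s,u)\mapsto u\mc{P}_1$. In its Lie algebra $\R^R\oplus\mc{P}_1$, the bracket of $s$ and $u$ is, up to sign, the derivative of $u$ in the direction $s$. Hence $H_1=H$ and $H_i=\mc{P}_i$ ($i\ge2$) define a filtration of degree $k$. We use the basis consisting of the standard basis of $\R^R$ and the maps $\binom{t}{\alpha}e_i$ in $\mc{P}_1$, ordered according to this filtration. It has $D^{O(1)}$ elements, and the structure constants have controlled height.

Let $\Lambda=H\cap\wt\Lambda$. In the coordinates $(s,u)$ this group lies between $q\Z^{\dim H}$ and $q^{-1}\Z^{\dim H}$. Since $(s,u)=\exp(s)\exp(u)$, the change to exponential coordinates and its inverse are polynomial maps of degree at most $k$, with no constant term and with coefficients of controlled height. So $H/\Lambda$ is a controlled nilmanifold.

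By Lemma \ref{lem:basic}(ii), write $u_0=c\lambda$, where $c$ has coefficients of controlled norm and $(0,\lambda)\in\wt\Lambda$. Define
\[
h(x,y)=(0,c)^{-1}\,\wt h(x,y)\,(0,\lambda)^{-1}=(0,c^{-1}u_y\lambda^{-1})\cdot\big[(0,\lambda)(x/n,0)(0,\lambda)^{-1}\big].
\]
The second factor is a homomorphism $\Z^R\to H$. For the first factor, note that $(t,y)\mapsto c(t)^{-1}g(nt,y)\lambda(t)^{-1}$ is a polynomial map into $G$ that vanishes when $y=0$. It therefore equals $\sum_{\beta\ne0}c_\beta(t)\binom{y}{\beta}$ with $c_\beta\in\mc{P}_{|\beta|}\subseteq H_{|\beta|}$. Thus $h$ is a polynomial map into $H$, and $h\Lambda$ is well defined on $S\times V$.

Finally, $\chi'=F'\circ h$, where $F'(z)=\wt F((0,c)z)$ is a 1-bounded function on $H/\Lambda$. On a ball of controlled radius, only a controlled number of terms of $\wt F$ contribute, and each has controlled Euclidean Lipschitz constant. So $F'$ has controlled Lipschitz constant by Lemma \ref{lem:basic}(iii).
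\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
Split each $\Z_{n_i}$ into at most two intervals of at most $\lceil n_i/2\rceil$ elements. By the triangle inequality, one of the resulting boxes $B$ satisfies $\|f1_{B\times V}\|_{U^{k+1}}\ge2^{-R}\delta$. Translating $f$, we may assume that $B=\prod_i\{0,\ldots,m_i\}$ with $2m_i<n_i$. Define $\iota:\Z^R\to\Z$ by $\iota(x)=\sum_ix_in_1\cdots n_{i-1}$. Put $f'(\iota(x),y)=f(x,y)$ for $x\in B$, and $f'=0$ elsewhere.

Let $z=x-x'-x''+x'''$, with all four points in $B$. Then $|z_i|<n_i$ for each $i$. It follows that $|\iota(z)|<|S|$, and that $\iota(z)=0$ only if $z=0$. So $z$ vanishes in $S$ if and only if $\iota(z)$ vanishes in $\Z_N$. Hence $\iota$ is injective on $B$, and it induces a bijection between the cubes of $S$ lying in $B$ and the cubes of $\Z_N$ lying in $\iota(B)$. This gives
\[
\|f'\|_{U^{k+1}}^{2^{k+1}}=(|S|/N)^{k+2}\,\|f1_{B\times V}\|_{U^{k+1}}^{2^{k+1}},
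\]
and (i) follows.

For (ii), let $\tau=e^{-D}/(8R)$ and $\rho(t)=\prod_i\rho_i(t_i)$, where $\rho_i$ equals $1$ on $[0,m_i/n_i]$ and decreases linearly to $0$ at distance $\tau$ from this interval. The number of $x\in\Z^R\setminus B$ with $\rho(x/n)>0$ is at most $((1+2\tau)^R-1)|S|\le e^{-D}|S|/2$. So Lemma \ref{lem:periodize}, applied to $(x,y)\mapsto\chi(\iota(x),y)$, gives the required $\chi'$.
\end{proof}

\section{Gluing nilsequences}\label{sec:glue}

\noindent In this section $P\ge4$ is an integer, and $V$ is a non-trivial finite abelian group whose order $M$ has all its prime factors greater than $P$. We identify $A\in V^m$ with the homomorphism $\Z_M^m\to V$ sending $e_i$ to the $i$-th entry of $A$.

\begin{defn}
Let $k\ge0$ and $m=2^{k+3}$. A 1-bounded function $f:V\to\mb{C}$ is \emph{$(k,D)$-locally structured} if, for a proportion at least $e^{-D}$ of all $A\in V^m$, there is a nilsequence $\chi_A$ on $\Z_M^m$ of degree $k$ and size at most $D$ with $|\langle f\circ A,\chi_A\rangle|\ge e^{-D}$.
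\end{defn}

We shall prove that local structure implies global structure.

\begin{theorem}\label{thm:glue}
For every $k\ge0$ there is $C=C(k)$ such that, if $P\ge\exp(D^C)$, then every $(k,D)$-locally structured function on $V$ has substantial correlation with a controlled nilsequence of degree $k$ on $V$.
\end{theorem}

Call a $b$-tuple $T$ of vectors in $\Z_M^m$, or the corresponding map $\Z_M^b\to\Z_M^m$, \emph{primitive} if it is linearly independent modulo every prime factor of $M$. Equivalently, $T$ extends to a basis. The group $\mathrm{GL}_m(\Z_M)$ acts transitively on primitive $b$-tuples. If $T$ is primitive and $A\in V^m$ is uniform, then $AT$ is uniform on $V^b$.

\begin{lemma}\label{lem:sample}
Let $T$ be a uniformly random $b$-tuple in $\Z_M^m$.
\begin{enumerate}
\item If $m\ge b+1$, then $T$ is primitive with probability at least $1-2/P$.
\item Let $m\ge2b+2$, let $y_0\in V$, and let $A\in V^m$ be uniform subject to $Ae_1=y_0$. Then $\E_A|\E_Th(AT)-\E h|^2\le8/P$ for every 1-bounded $h:V^b\to\mb{C}$.
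\end{enumerate}
\end{lemma}

\begin{proof}
The probability of failure in (i) is at most $\sum_{p>P}\sum_{0\le i<b}p^{i-m}\le\sum_{p>P}2p^{-2}\le2/P$. For (ii), expand the square using independent copies $T,T'$. By (i), with probability at least $1-2/P$ their $2b$ vectors form a primitive tuple after the first coordinate is deleted. In that case $(AT,AT')$ is uniform on $V^{2b}$, and the pair contributes zero. Any other pair contributes at most $4$.
\end{proof}

Theorem \ref{thm:glue} rests on two propositions. The first is an agreement test, and it is used to prove the second.

\begin{proposition}\label{prop:agree}
For every $k\ge1$ there is $C=C(k)$ such that the following holds. Let $\eta\in(0,\frac12]$, $P\ge\eta^{-C}$ and $b\ge2k+6$, and let $X=G/\Sigma$ be a $k$-step nilspace as in Section \ref{sec:prelims}. Let $\mc{B}\subseteq V^b$, and for each $B\in\mc{B}$ let $\sigma_B:\Z_M^b\to X$ be a morphism. Suppose that some map $\psi:V\to X$ satisfies
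\begin{equation}\label{eq:agree}
\Pb\big(B\in\mc{B},\ \sigma_B(u)=\psi(Bu)\big)\ge\eta,
\end{equation}
where $B\in V^b$ is uniform and $u\in\Z_M^b$ is an independent uniform primitive vector. Then there is a morphism $\varphi:V\to X$ with $\Pb(B\in\mc{B},\ \sigma_B=\varphi\circ B)\ge\eta^2/20$.
\end{proposition}

\begin{proposition}\label{prop:lower}
For every $k\ge1$ there is $C=C(k)$ such that the following holds. If $P\ge\exp(D^C)$ and $f:V\to\mb{C}$ is $(k,D)$-locally structured, then there is a controlled nilsequence $\chi$ of degree $k$ on $V$ such that $f\ol\chi$ is $(k-1,D^{O(1)})$-locally structured.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:glue} assuming Proposition \ref{prop:lower}]
We use induction on $k$. Nilsequences of degree $0$ are constant. So for $k=0$ we have $|\E f\circ A|\ge e^{-D}$ for a proportion at least $e^{-D}$ of all $A\in V^8$. Lemma \ref{lem:sample}(ii) with $b=1$, averaged over $y_0$, then gives $|\E f|\ge e^{-D}/2$. For $k\ge1$, take $\chi$ from Proposition \ref{prop:lower}. By induction, $f\ol\chi$ has substantial correlation with a controlled nilsequence $\chi'$ of degree $k-1$. By Lemma \ref{lem:basic}(iv), the product $\chi\chi'$ is as required.
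\end{proof}

\subsection{An agreement test for morphisms}\hfill\\
Proposition \ref{prop:agree} is a nilspace analogue of the low-degree tests of Raz--Safra \cite{RS} and Arora--Sudan \cite{AS}. The idea of conditioning on the value at one point, to turn rare agreement into almost certain agreement, comes from \cite{IKW} and \cite{BDL}. We first need a substitute for the Schwartz--Zippel lemma.

\begin{lemma}\label{lem:SZ}
Two distinct morphisms $\Z_M^b\to X$ agree on a proportion at most $\kappa:=(k/P)^{1/2^k}$ of $\Z_M^b$. If $b\ge2$, they agree on a proportion at most $2\kappa$ of the primitive vectors.
\end{lemma}

\begin{proof}
In the first factor of $X$ in which they differ, the morphisms differ by a non-zero polynomial $Q$, of exact degree $i\le k$ say, with values in an abelian group. Let $\alpha$ be the density of the zero set of $Q$. If $i=0$ then $\alpha=0$. Otherwise, the $i$-fold difference of $Q$ is a non-zero multi-additive function of the $i$ increments. Proper subgroups of $\Z_M^b$ have index greater than $P$, so this function is non-zero with probability at least $(1-1/P)^i\ge1-k/P$. By the Cauchy--Schwarz inequality, the zero set contains a proportion at least $\alpha^{2^i}$ of all $i$-cubes. Hence $\alpha^{2^k}\le k/P$. The last claim follows from Lemma \ref{lem:sample}(i).
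\end{proof}

The next lemma is the majority argument of \cite{BLR}, carried out with the tricubes of \cite{ACS}.

\begin{lemma}\label{lem:correct}
Let $n=k+1$ and $\beta<2^{-n}/(2n)$. If $\Phi:V\to X$ maps all but a proportion $\beta$ of the $n$-cubes to cubes, then $\Phi$ agrees with a morphism outside a set of density at most $2\beta$.
\end{lemma}

\begin{proof}
For $x\in V$ and $h\in V^n$, write $\Phi_h(x)=z$ if the map $v\mapsto\Phi(x+v\cdot h)$ becomes a cube when its value at $v=0$ is replaced by $z$. There is at most one such $z$. Fix $x$ and take $h$ uniform. Each face $\{v_i=1\}$ is a uniform $k$-cube, so by corner completion $\Phi_h(x)$ exists with probability at least $1-n\beta$.

Now resample one entry $h_i$. The old and new faces $\{v_i=1\}$ together form a uniform $n$-cube. If $\Phi$ maps this to a cube, then by concatenation $\Phi_h(x)$ is unchanged. Resampling all entries in turn, we get $\Phi_h(x)=\Phi_{h'}(x)$ with probability at least $1-2n\beta$ for independent $h,h'$. So for \emph{every} $x$ there is $\varphi(x)\in X$ with $\Pb_h(\Phi_h(x)=\varphi(x))\ge1-2n\beta\ge\frac12$. Since $\Pb_{x,h}(\Phi_h(x)=\Phi(x))\ge1-\beta$, the maps $\Phi$ and $\varphi$ differ on a set of density at most $2\beta$.

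Given any cube $(x+v\cdot h)_v$, take $s\in V^n$ uniform and consider the grid of points $x+w_1+\cdots+w_n$ with $w_i\in\{0,s_i,h_i\}$. Label its $2^n$ outer vertices using $\varphi$, and the others using $\Phi$. The grid consists of $2^n$ small cubes. Each has exactly one outer vertex, and its edge vectors from that vertex are uniform on $V^n$. As $2^n\cdot2n\beta<1$, for some $s$ all the labelled small cubes are cubes of $X$. Concatenating them shows that $(\varphi(x+v\cdot h))_v$ is a cube.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:agree}]
Let $\zeta=\eta^{-1}P^{-1/2^{k+1}}$. By taking $C$ large, we make $\zeta/\eta^2$ as small as we wish.

Call $y\in V$ \emph{popular} if the event in \eqref{eq:agree} has probability at least $\eta/2$ given $Bu=y$. With probability at least $\eta/2$, that event holds and $Bu$ is popular. Let $\mc{B}'$ be the set of $B\in\mc{B}$ for which this happens for a proportion at least $\eta/4$ of the primitive vectors $u$.

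Take $B\in V^b$ and $U\in\mathrm{GL}_b(\Z_M)$ uniform and independent. Put $A=BU$ and $a_i=Ae_i$, and put $\sigma=\sigma_B\circ U$ when $B\in\mc{B}$. Then $A$ is uniform, and the event
\[
\mc{E}=\{B\in\mc{B}',\ \sigma(e_1)=\psi(a_1)\}
\]
has probability at least $\eta/4$.

We first show that on $\mc{E}$ the value $\sigma(e_2)$ is almost determined by $(a_1,a_2)$. Let $(B',U')$ be a conditionally independent copy of $(B,U)$ given $(a_1,a_2)$, with corresponding $\sigma'$ and $\mc{E}'$. Let $\tau,\tau'$ be the restrictions of $\sigma,\sigma'$ to $\Z_M^2\times\{0\}$. The joint law is unchanged if both $U$ and $U'$ are multiplied on the right by the same element of $\mathrm{GL}_2(\Z_M)$, acting on the first two coordinates. Averaging over this element and using Lemma \ref{lem:SZ}, we obtain
\[
\Pb\big(\mc{E},\ \mc{E}',\ \sigma(e_2)\ne\sigma'(e_2)\big)\le\Pb\big(B,B'\in\mc{B},\ \tau\ne\tau',\ \tau(e_1)=\tau'(e_1)\big)\le2\kappa.
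\]
Given $(a_1,a_2)$, let $p_z$ be the conditional probability of $\mc{E}\cap\{\sigma(e_2)=z\}$, let $p=\sum_zp_z$, and let $\Phi(a_1,a_2)$ be a value $z$ maximizing $p_z$. The left side above is the mean of $\sum_zp_z(p-p_z)$, which is at least $(p-\max_zp_z)^2$. Hence $\Pb(\mc{E},\ \sigma(e_2)\ne\Phi(a_1,a_2))\le\sqrt{2\kappa}$.

Multiplying $U$ on the right by matrices that fix $e_1$, we can replace $e_2$ here by any $t$ such that $(e_1,t)$ is primitive. So for an independent uniform $t\in\Z_M^b$ we have
\[
\Pb\big(\mc{E},\ \sigma(t)\ne\Phi(a_1,At)\big)\le\kappa_1:=\sqrt{2\kappa}+2/P.
\]
Therefore the random variable $\Pb(\mc{E}\mid a_1)-\frac{\eta}{8\kappa_1}\Pb(\mc{E},\ \sigma(t)\ne\Phi(a_1,At)\mid a_1)$ has mean at least $\eta/8$. Fix a value $y_0$ of $a_1$ at which it is at least $\eta/8$. Write $\Phi=\Phi(y_0,\cdot)$, and let $\Pb^*$ denote probability conditioned on $\mc{E}\cap\{a_1=y_0\}$. Then $\Pb(\mc{E}\mid a_1=y_0)\ge\eta/8$ and
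\begin{equation}\label{eq:star1}
\Pb^*\big(\sigma(t)\ne\Phi(At)\big)\le8\kappa_1/\eta=O(\zeta).
\end{equation}
Let $i\le k+2$, and let $T$ be an independent uniform $i$-tuple in $\Z_M^b$. Since $b\ge2i+2$, Lemma \ref{lem:sample}(ii) and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:star2}
\big|\Pb^*(AT\in W)-|W|/|V|^i\big|\le8/\sqrt{\eta P}=O(\zeta)\quad\text{for every }W\subseteq V^i.
\end{equation}

Let $c$ be a uniform $(k+1)$-cube in $\Z_M^b$. Since $\sigma\circ c$ is a cube, \eqref{eq:star1} shows that $\Phi\circ A\circ c$ is a cube with $\Pb^*$-probability $1-O(\zeta)$. By \eqref{eq:star2} with $i=k+2$, the map $\Phi$ sends all but a proportion $O(\zeta)$ of the $(k+1)$-cubes of $V$ to cubes. Lemma \ref{lem:correct} now gives a morphism $\varphi$ equal to $\Phi$ outside a set of density $O(\zeta)$. By \eqref{eq:star1} and \eqref{eq:star2}, we have $\Pb^*(\sigma(t)\ne\varphi(At))=O(\zeta)$.

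Let $W$ be the set of popular $y$ with $\varphi(y)=\psi(y)$. By the definition of $\mc{B}'$, we have $\Pb^*(At\in W)\ge\eta/4-O(\zeta)$. So $W$ has density at least $\eta/5$, by \eqref{eq:star2}. As the points of $W$ are popular, it follows that $\Pb(B\in\mc{B},\ \sigma_B(u)=\varphi(Bu))\ge\eta^2/10$. By Lemma \ref{lem:SZ}, the tuples $B$ with $\sigma_B\ne\varphi\circ B$ contribute at most $2\kappa\le\eta^2/20$ to this probability.
\end{proof}

\subsection{Lowering the degree}\hfill\\
From now on we assume that $P$ exceeds each of the boundedly many controlled bounds that occur below. None of these bounds depends on $P$.

Let $\mc{O}$ be the ring of rationals with denominator coprime to $M$. It contains every rational of controlled height that we shall meet. In particular, for each group $G=\R^d$ below, the set $G(\mc{O})=\mc{O}^d$ is a subgroup containing the given lattice. The following lemma lets us pass from $G(\mc{O})$ back to a lattice of our choice.

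\begin{lemma}\label{lem:dilate}
Let $\Gamma=q\Z^d$ be a subgroup of $G$, with $q$ coprime to $M$. Let $M\Z^n\le L\le\Z^n$, and let $g,g':\Z^n\to G$ be polynomial maps vanishing at $0$. There is $w_0$ coprime to $M$ such that every multiple $w$ of $w_0$ has the following properties.
\begin{enumerate}
\item If $gG(\mc{O})$ is $L$-periodic, then $x\mapsto g(wx)\Gamma$ is $L$-periodic.
\item If $gG(\mc{O})=g'G(\mc{O})$, then $g(wx)\Gamma=g'(wx)\Gamma$ for all $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ be a polynomial of degree at most $k$, on a free abelian group of finite rank, with values in $\mc{O}^d$ and $\lambda(0)=0$. Its monomial coefficients lie in $\mc{O}^d$, because $k!$ is a unit in $\mc{O}$. So $\lambda(wx)\in q\Z^d$ whenever $w$ is divisible by $q$ times their least common denominator. Apply this to $(x,l)\mapsto g(x)^{-1}g(x+l)$ on $\Z^n\times L$, and to $g^{-1}g'$.
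\end{proof}

We always choose $w\equiv1\pmod M$, so that dilation by $w$ does not change any $L$-periodic map. One $w$ can serve for finitely many applications of the lemma, and its magnitude affects none of our bounds.

Next we show that, for periodic maps, the smooth and rational factors in Theorem \ref{thm:Leng} can be removed. For closely related statements, see \cite{LengPer}.

\begin{lemma}\label{lem:exact}
Let $b$, $G/\Gamma$, $F$ and $\xi$ be as in Theorem \ref{thm:Leng}. Let $\varphi:\Z_M^b\to G/\Gamma$ be a morphism with $\varphi(0)=\Gamma$ and $|\E F\circ\varphi|\ge e^{-D}$. Then there are a subalgebra $J$ of controlled height with $\xi(J\cap G_k)=\{0\}$, and a polynomial map $j:\Z^b\to J$ with $j(0)=0$, such that $j(u)\Gamma=\varphi(u)$ for all $u$.
\end{lemma}

\begin{proof}
Lift $\varphi$ to a polynomial map $g$. For each large multiple $N$ of $M$, Theorem \ref{thm:Leng} gives $g=\varepsilon_Nj_N\gamma_N$. The polynomial $\gamma_N(0)^{-1}\gamma_N$ vanishes at $0$, and its coefficients have a controlled common denominator. So there is a controlled integer $s\ge1$ with $\gamma_N(su)\Gamma=\gamma_N(0)\Gamma$ for all $u$. By Lemma \ref{lem:basic}(ii), this coset has a representative $\gamma_0$ of controlled height. Along a subsequence, $J$, $s$ and $\gamma_0$ do not depend on $N$, and the polynomials $\varepsilon_N$ converge to a constant $\varepsilon$ of controlled norm.

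The group $J\cap\gamma_0\Gamma\gamma_0^{-1}$ contains $q'\Z^{\dim J}$ for some controlled $q'$. By Lemma \ref{lem:basic}(ii), we can therefore replace $j_N(s\,\cdot)$ by a polynomial map into $J$ with coefficients of controlled norm, without changing the cosets $j_N(su)\gamma_0\Gamma$. Along a further subsequence these maps converge to a polynomial map $j_\infty$ into $J$, and
\[
\varphi(su)=\varepsilon\,j_\infty(u)\,\gamma_0\Gamma\quad\text{for all }u\in\Z^b.
\]
Let $c=\varepsilon j_\infty(0)$. Then $c\gamma_0$ is an element of $\Gamma$ of controlled norm, so $c$ has controlled height and $c^{-1}\Gamma=\gamma_0\Gamma$. The map $j(u)=c\,j_\infty(0)^{-1}j_\infty(u)\,c^{-1}$ satisfies $j(0)=0$ and $j(u)\Gamma=\varphi(su)$. It takes values in $cJc^{-1}$, which has controlled height and has the same intersection as $J$ with the central subgroup $G_k$. To finish, replace $j(u)$ by $j(s'u)$, where $ss'\equiv1\pmod M$.
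\end{proof}

We also need the vector-valued nilcharacters of \cite{GTZ}, with bounds.

\begin{lemma}\label{lem:nilchar}
Let $H/\Lambda$ be a controlled nilmanifold of degree $k$, and let $\xi$ be a linear functional on $H_k$ of controlled height with $\xi(\Lambda\cap H_k)\subseteq\Z$. Then there is a controlled number of functions $\Theta_i$ on $H/\Lambda$, with vertical frequency $\xi$ and controlled Lipschitz constants, such that $\sum_i|\Theta_i|^2=1$.
\end{lemma}

\begin{proof}
Write $x=(x',x'')$, where $x''$ lists the coordinates in $H_k$, so that $x'$ represents the image of $x$ in $H/H_k$. Let $\beta(x')=\max(0,1-|x'|/\tau)$ and
\[
\Theta(x)=\sum_{\lambda\in\Lambda/(\Lambda\cap H_k)}\beta\big((x\lambda)'\big)\,e\big(\xi((x\lambda)'')\big).
\]
For a sufficiently small substantial $\tau$, at most one term is non-zero at each point. Then $\Theta$ is a 1-bounded function on $H/\Lambda$ with vertical frequency $\xi$ and $\Theta(0)=1$. Its Lipschitz constant is controlled, by Lemma \ref{lem:basic}(iii). Let $(c_i)$ be a sufficiently fine net, of controlled cardinality, in the box given by Lemma \ref{lem:basic}(ii). Then $\Omega(x)=\sum_i|\Theta(c_i^{-1}x)|^2\ge\frac14$ everywhere. Take $\Theta_i(x)=\Theta(c_i^{-1}x)\,\Omega(x)^{-1/2}$.
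\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $b=2^{k+2}$ and $m=2b$. Note that $b\ge2k+6$.

\smallskip
\emph{Step 1: normalizing the local nilsequences.} Write a given $\chi_A$ as $F\circ g$ with $g:\Z^m\to G$ polynomial. Write $g(0)=c\gamma$ with $|c|$ controlled and $\gamma\in\Gamma$. Replacing $g$ by $c^{-1}g\gamma^{-1}$ and $F$ by $F(c\,\cdot)$, we may assume that $g(0)=0$. By Lemmas \ref{lem:basic}(i) and \ref{lem:dilate}(i), we may also assume that $\Gamma=q\Z^d$ with $q$ controlled.

Convolve $F$ with a Fej\'er kernel on the torus $G_k/(\Gamma\cap G_k)$. This approximates $F$ uniformly, within $e^{-D}/2$, by a sum of a controlled number of functions with vertical frequencies of controlled height. Each of them is 1-bounded, with Lipschitz constant at most that of $F$. One of them retains a substantial correlation with $f\circ A$.

The number of possible filtered brackets, integers $q$ and frequencies is controlled. So there are a single controlled nilmanifold $G/\Gamma$, a single frequency $\xi$, a substantial $\eta$, and a set $\mc{A}\subseteq V^m$ of density at least $\eta$, such that
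\[
|\langle f\circ A,F_A\circ\varphi_A\rangle|\ge\eta\quad\text{for all }A\in\mc{A}.
\]
Here $\varphi_A:\Z_M^m\to G/\Gamma$ is a morphism with $\varphi_A(0)=\Gamma$, and $F_A$ is 1-bounded, with controlled Lipschitz constant and vertical frequency $\xi$.

\smallskip
\emph{Step 2: comparing them on overlaps.} Let $\omega=(A,T)$, where $A\in V^m$ is uniform and $T$ is an independent uniform primitive $b$-tuple in $\Z_M^m$. Then $B=AT$ is uniform on $V^b$. Call $\omega$ \emph{good} if $A\in\mc{A}$ and
\begin{equation}\label{eq:good}
|\langle f\circ B,\,F_A\circ\varphi_A\circ T\rangle|\ge\eta/2.
\end{equation}
For uniform $u\in\Z_M^b$, the vector $Tu$ is within $4/P$ of uniform in total variation, by Lemma \ref{lem:sample}(i). So for each $A\in\mc{A}$, the left side of \eqref{eq:good} has mean at least $3\eta/4$ over $T$. Hence $\omega$ is good with probability at least $\eta^2/4$.

For good $\omega$, let $\chi_\omega$ be the unimodular multiple of $F_A\circ\varphi_A\circ T$ with $\langle f\circ B,\chi_\omega\rangle>0$. Otherwise let $\chi_\omega=0$. Let $\omega'=(A',T')$ be a conditionally independent copy of $\omega$ given $B$. By the Cauchy--Schwarz inequality,
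\[
\E\langle\chi_\omega,\chi_{\omega'}\rangle=\E\big\|\E(\chi_\omega\mid B)\big\|_2^2\ge\big(\E\langle f\circ B,\chi_\omega\rangle\big)^2\ge\eta^6/64.
\]
So $|\langle\chi_\omega,\chi_{\omega'}\rangle|\ge\eta^6/128$ with probability at least $\eta^6/128$. For each such pair we apply Lemma \ref{lem:exact} on $(G\times G)/(\Gamma\times\Gamma)$ to the function $F_A\otimes\ol{F_{A'}}$, which has frequency $(\xi,-\xi)$. We then choose the most frequent subalgebra $J$. It has controlled height and satisfies
\begin{equation}\label{eq:J}
\xi(z)=\xi(z')\quad\text{for all }(z,z')\in J\cap(G_k\times G_k).
\end{equation}
Say that $\omega$ is \emph{linked} to $\omega'$ if both are good, $AT=A'T'$, and there is a polynomial map $(j,j'):\Z^b\to J$ vanishing at $0$ such that
\begin{equation}\label{eq:link}
j(u)\Gamma=\varphi_A(Tu),\qquad j'(u)\Gamma=\varphi_{A'}(T'u)\qquad\text{for all }u.
\end{equation}
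We have shown that this happens with a substantial probability $\eta_1$.

\smallskip
\emph{Step 3: passing to a common factor.} We use Goursat's construction. Let $K,K'\le G$ be the two projections of $J$, and let $I=\{x:(x,0)\in J\}$, an ideal of $K$. Let $\pi:K\to H=K/I$ be the quotient map, and filter $H$ by $H_i=\pi(K\cap G_i)$. There is a homomorphism $\pi':K'\to H$ with $\pi'(x')=\pi(x)$ for all $(x,x')\in J$. Both $\pi$ and $\pi'$ are restrictions of linear maps of controlled height, so they send points of $\Gamma$ into $H(\mc{O})$. Putting $X=H/H(\mc{O})$, we get well-defined maps
\[
\Pi:K\Gamma/\Gamma\to X,\quad x\Gamma\mapsto\pi(x)H(\mc{O}),\qquad\Pi':K'\Gamma/\Gamma\to X,\quad x'\Gamma\mapsto\pi'(x')H(\mc{O}),
\]
where $x\in K$ and $x'\in K'$.

For each $B\in V^b$, fix $\omega'_B=(A',T')$ with $A'T'=B$ so as to maximize the conditional probability, given $B$, that $\omega$ is linked to $\omega'_B$. Let $\mc{B}$ be the set of $B$ for which this probability is positive, and for $B\in\mc{B}$ put $\sigma_B(u)=\Pi'(\varphi_{A'}(T'u))$. Call $\omega=(A,T)$ \emph{consistent} if it is linked to $\omega'_{AT}$. This has probability at least $\eta_1$. If $\omega$ is consistent, then $AT\in\mc{B}$, and by \eqref{eq:link} we have
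\begin{equation}\label{eq:cons}
\sigma_{AT}(u)=\pi(j(u))H(\mc{O})=\Pi(\varphi_A(Tu))\quad\text{for all }u.
\end{equation}
In particular, each $\sigma_B$ is a morphism $\Z_M^b\to X$ with $\sigma_B(0)=H(\mc{O})$.

\smallskip
\emph{Step 4: finding a global morphism.} Take $A\in V^m$ uniform, and an independent uniform primitive vector $t\in\Z_M^m$. Then choose $(T_1,u_1)$ and $(T_2,u_2)$ independently and uniformly among the pairs consisting of a primitive $b$-tuple $T$ and a primitive vector $u$ with $Tu=t$. Each $(A,T_i)$ has the law of $\omega$. By the Cauchy--Schwarz inequality, both are consistent with probability at least $\eta_1^2$. In that case \eqref{eq:cons} gives
\[
\sigma_{AT_1}(u_1)=\Pi(\varphi_A(t))=\sigma_{AT_2}(u_2).
\]

By transitivity, $t,u_1,u_2$ are independent uniform primitive vectors. Given these, change basis in the domain of $T_i$ so that $u_i=e_1$. Then $T_i$ is a uniform primitive tuple with first vector $t$. Apply Lemma \ref{lem:sample}(i) in $\Z_M^m/\langle t\rangle\cong\Z_M^{2b-1}$, noting that conditioning each $T_i$ to be primitive only increases the relevant probability. We find that $t$ and the other $2b-2$ vectors form a primitive tuple with probability at least $1-2/P$. When they do, their images under $A$ are independent and uniform.

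It follows that, up to an error $2/P$ in total variation, the pairs $(AT_1,u_1)$ and $(AT_2,u_2)$ are conditionally independent copies, given $y=Bu$, of the pair $(B,u)$ in Proposition \ref{prop:agree}. For each $y$, fix the second copy $(B_2,u_2)$ so as to maximize the probability of agreement, and put $\psi(y)=\sigma_{B_2}(u_2)$ (or any value if $B_2\notin\mc{B}$). Then \eqref{eq:agree} holds with $\eta_1^2/2$ in place of $\eta$. So there are a morphism $\varphi:V\to X$ and a set $\mc{B}_1\subseteq\mc{B}$, of substantial density in $V^b$, such that $\sigma_B=\varphi\circ B$ for all $B\in\mc{B}_1$. In particular $\varphi(0)=H(\mc{O})$.

\smallskip
\emph{Step 5: constructing global nilsequences.} By \eqref{eq:J}, the functional $\xi$ vanishes on $I\cap G_k$. So there is a functional $\xi_H$ on $H_k$, of controlled height, with $\xi=\xi_H\circ\pi$ on $K\cap G_k$. Choose a controlled $q_1$ such that $\Lambda=q_1\Z^{\dim H}$ is a subgroup and $\xi_H(\Lambda\cap H_k)\subseteq\Z$.

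Write $V=\Z^n/L$. By Lemmas \ref{lem:lift} and \ref{lem:dilate}(i), the morphism $\varphi$ lifts to a polynomial map $h:\Z^n\to H$ such that $h(0)=0$ and $h\Lambda$ is $L$-periodic. Take the functions $\Theta_i$ given by Lemma \ref{lem:nilchar} for $\xi_H$. Then the $\chi_i=\Theta_i\circ h$ are controlled nilsequences of degree $k$ on $V$, and $\sum_i|\chi_i|^2=1$.

\smallskip
\emph{Step 6: cancelling the top degree.} Choose a controlled $q_2$ such that, in the coordinates of $K$, the set $\Gamma_K=q_2\Z^{\dim K}$ is a subgroup of $\Gamma\cap\pi^{-1}(\Lambda)$. Let $B\in\mc{B}_1$, and lift it to a homomorphism $\wt B:\Z^b\to\Z^n$. Choose a consistent $(A,T)$ with $AT=B$, and let $j$ be as in \eqref{eq:link}.

Since $K\cap\Gamma\subseteq K(\mc{O})$, the map $jK(\mc{O})$ is $M\Z^b$-periodic. By \eqref{eq:cons}, we have $\pi(j(u))H(\mc{O})=h(\wt Bu)H(\mc{O})$. Apply both parts of Lemma \ref{lem:dilate}, and replace $j$ by $j(w\,\cdot)$. Then $j\Gamma_K$ is $M\Z^b$-periodic, and
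\[
j(u)\Gamma=\varphi_A(Tu),\qquad\pi(j(u))\Lambda=h(w\wt Bu)\Lambda=h(\wt Bu)\Lambda.
\]
Therefore
\[
F_A(\varphi_A(Tu))\,\ol{\chi_i(Bu)}=\Psi_i(j(u)),\qquad\text{where }\Psi_i(x)=F_A(x)\,\ol{\Theta_i(\pi(x))}.
\]
The function $\Psi_i$ on $K/\Gamma_K$ is 1-bounded and has controlled Lipschitz constant. It is invariant under $K\cap G_k$, because the two vertical frequencies cancel. Taking the quotient by $K\cap G_k$, we see that $\Psi_i\circ j$ is a controlled nilsequence of degree $k-1$ on $\Z_M^b$.

Finally, $(A,T)$ is good and $\sum_i|\chi_i|^2=1$, so
\[
\Big|\sum_i\big\langle(f\ol{\chi_i})\circ B,\,\Psi_i\circ j\big\rangle\Big|=|\langle f\circ B,\,F_A\circ\varphi_A\circ T\rangle|\ge\eta/2.
\]
The number of indices $i$ is controlled. Hence one index gives a substantial correlation for a substantial proportion of all $B\in V^b$. Since $b=2^{(k-1)+3}$, this says that $f\ol{\chi_i}$ is $(k-1,D^{O(1)})$-locally structured.
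\end{proof}

\section{Proof of the inverse theorems}\label{sec:proof}

\noindent We first combine the two steps for groups whose order has no small prime factor.

\begin{theorem}\label{thm:rough}
For every $k\ge1$ there is $C=C(k)$ such that the following holds. Let $V$ be a finite abelian group such that every prime factor of $|V|$ exceeds $\exp(D^C)$, and let $f:V\to\mb{C}$ be 1-bounded with $\|f\|_{U^{k+1}}\ge e^{-D}$. Then $f$ has substantial correlation with a controlled nilsequence of degree $k$ on $V$.
\end{theorem}

\begin{proof}
We may assume that $V$ is non-trivial. Use the notation of Section \ref{sec:glue}, with $P=\lfloor\exp(D^C)\rfloor$ and $m=2^{k+3}$. By Lemma \ref{lem:sample}(i), the $k+2$ parameters of a uniform $(k+1)$-cube in $\Z_M^m$ form a primitive tuple with probability at least $1-2/P$. Hence
\[
\E_{A\in V^m}\|f\circ A\|_{U^{k+1}}^{2^{k+1}}\ge\|f\|_{U^{k+1}}^{2^{k+1}}-4/P.
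\]
So $\|f\circ A\|_{U^{k+1}}\ge e^{-D}/2$ for a substantial proportion of all $A$. By Theorem \ref{thm:rank} on $\Z_M^m$, the function $f$ is $(k,D^{O(1)})$-locally structured. Now apply Theorem \ref{thm:glue}.
\end{proof}

For the main theorem, we trade the part of the group at small primes for a cyclic group of large prime order.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $R$ is an integer. Here the words controlled and substantial refer to the parameter $R+\log(2/\delta)$. Let $P$ be a controlled integer such that Theorem \ref{thm:rough} applies to functions of norm at least $2^{-R-2}\delta$ on groups whose order has only prime factors greater than $P$. For $C$ large we have $P\le e^D$.

Write $\ab=S_0\times V$, where $S_0$ is the product of the Sylow $p$-subgroups with $p\le P$. By hypothesis $S_0$ has rank at most $R$. Let $S=S_0\times\Z_P$, and regard $f$ as a function on $S\times V$ that does not depend on the new coordinate. This does not change its norm. Choose a prime $N$ with $|S|<N\le2|S|$, so that $N>P$.

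Proposition \ref{prop:transfer}(i) gives a function $f'$ on $\Z_N\times V$ of norm at least $2^{-R-2}\delta$. By Theorem \ref{thm:rough}, it has substantial correlation with a controlled nilsequence of degree $k$, which we pull back to $\Z\times V$. By Proposition \ref{prop:transfer}(ii), the function $f$ has substantial correlation with a controlled nilsequence of degree $k$ on $S\times V$. For some value of the coordinate in $\Z_P$, the restriction of this nilsequence to the corresponding coset of $\ab$ has at least the same correlation with $f$.
\end{proof}

For Theorem \ref{thm:exp} we first separate the two variables. A related link between uniformity norms and cut norms, on products of groups of coprime orders, appears in \cite{CGStor}.

\begin{lemma}\label{lem:box}
Let $E,Y$ be finite abelian groups and let $r\le D$ be a positive integer, with $rE=\{0\}$ and $|\{y\in Y:ry=0\}|\le e^D$. If $f:E\times Y\to\mb{C}$ is 1-bounded and $\|f\|_{U^{k+1}}\ge e^{-D}$, then $|\langle f,u\otimes w\rangle|$ is substantial for some 1-bounded $u:E\to\mb{C}$ and $w:Y\to\mb{C}$.
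\end{lemma}

\begin{proof}
Below, $x,a$ range over $E$ and $y,b$ range over $Y$. Let $\|f\|_\square^4=\E_{x,y,a,b}\Delta_a\Delta_bf(x,y)$. It suffices to show that $\|f\|_\square$ is substantial, since we can then fix $x+a$ and $y+b$. We use induction on $k$. For $k=0$ we have $|\E f|\le\|f\|_\square$.

For $k\ge1$, let $W_b(\gamma)=\E_y|\E_x\Delta_bf(x,y)\ol{\gamma(x)}|^2$ for each character $\gamma\in\widehat E$. Note that $\sum_\gamma W_b(\gamma)\le1$. The induction hypothesis applies to $\Delta_hf$ for a substantial proportion of all $h\in E\times Y$. Together with Parseval's identity, this shows that
\[
\E_h\|\Delta_hf\|_\square^4=\E_{a,b}\big|\E_{x,y}\Delta_a\Delta_bf(x,y)\big|^2=\E_b\sum_\gamma W_b(\gamma)^2\ge2\eta
\]
for some substantial $\eta$. Let $\gamma_b$ maximize $W_b$, let $Y_0=\{b:W_b(\gamma_b)\ge\eta\}$, and let $\theta_a(b)=1_{Y_0}(b)\ol{\gamma_b(a)}$. As in \cite{Gow}, Fourier expansion in $y$ gives
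\[
\eta\le\E_b1_{Y_0}(b)W_b(\gamma_b)=\E_{x,a}\E_{y,b}\,\Delta_af(x,y+b)\,\ol{\Delta_af(x,y)}\,\theta_a(b)\le\E_a\|\theta_a\|_{U^2}.
\]
So the graph $\{(b,\gamma_b):b\in Y_0\}$ contains $|Y|^3\,\E_a\|\theta_a\|_{U^2}^4\ge\eta^4|Y|^3$ additive quadruples. By the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequality \cite{TV}, it has a subset $\Omega$ with $|\Omega|\ge\eta^{O(1)}|Y|$ whose $(r+1)$-fold sumset has at most $\eta^{-O(r)}|\Omega|$ elements.

The dilate $\{rz:z\in\Omega\}$ lies in $Y\times\{1\}$ and has at least $e^{-D}|\Omega|$ elements. For each character $\gamma$ occurring in $\Omega$, the sumset contains a translate of this dilate inside $Y\times\{\gamma\}$. So at most $e^D\eta^{-O(r)}$ characters occur in $\Omega$. For the most frequent one, $\E_bW_b(\gamma)$ is therefore substantial. Finally,
\[
\E_bW_b(\gamma)=\E_{x,a}\ol{\gamma(a)}\,|\E_y\Delta_af(x,y)|^2\le\|f\|_\square^4.\qedhere
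\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Here the parameter is $r+R+\log(2/\delta)$. At most $r^R$ elements of $Y$ satisfy $ry=0$, so Lemma \ref{lem:box} applies. We use the dual-function argument known as stashing \cite{PP,ManCS}.

For 1-bounded functions $f_v$ on $E\times Y$, indexed by $v\in\{0,1\}^{k+1}$, let
\[
\mc{I}=\Big|\E_{z,h}\prod_v\mc{C}^{|v|}f_v(z+v\cdot h)\Big|,
\]
where $\mc{C}$ is complex conjugation. The Gowers--Cauchy--Schwarz inequality gives $\mc{I}\le\min_v\|f_v\|_{U^{k+1}}$. Suppose that $\mc{I}$ is substantial, and fix a vertex $v$. Then $\mc{I}=|\langle f_v,\mc{D}\rangle|$ for a 1-bounded function $\mc{D}$ determined by the other functions. Replacing $f_v$ by $\mc{D}$ turns $\mc{I}$ into $\|\mc{D}\|_2^2\ge\mc{I}^2$, so $\|\mc{D}\|_{U^{k+1}}\ge\mc{I}^2$. By Lemma \ref{lem:box} applied to $\mc{D}$, we can replace $f_v$ by some $u_v\otimes w_v$ and keep $\mc{I}$ substantial.

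Start with $f_v=f$ for all $v$, and do this for each $v\ne0$ in turn. We find that $|\langle f,\mc{D}_E\otimes\mc{D}_Y\rangle|$ is substantial, where $\mc{D}_E$ and $\mc{D}_Y$ are the 1-bounded functions determined in the same way by $(u_v)_{v\ne0}$ and $(w_v)_{v\ne0}$. They satisfy $|\langle g,\mc{D}_E\rangle|\le\|g\|_{U^{k+1}(E)}$ for all $g$ on $E$, and likewise on $Y$.

Hence $y\mapsto\E_xf(x,y)\ol{\mc{D}_E(x)}$ has substantial $U^{k+1}(Y)$-norm. Theorem \ref{thm:main} gives a controlled nilsequence $\chi$ of degree $k$ on $Y$ such that $|\langle f,\mc{D}_E\otimes\chi\rangle|$ is substantial. This last quantity is at most the $U^{k+1}(E)$-norm of $\E_yf(\cdot,y)\ol{\chi(y)}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACS} O. Antol\'in Camarena, B. Szegedy, \emph{Nilspaces, nilmanifolds and their morphisms}, arXiv:1009.3825.
\bibitem{AS} S. Arora, M. Sudan, \emph{Improved low-degree testing and its applications}, Combinatorica 23 (2003).
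\bibitem{BTZ} V. Bergelson, T. Tao, T. Ziegler, \emph{An inverse theorem for the uniformity seminorms associated with the action of $\mb{F}_p^\infty$}, Geom. Funct. Anal. 19 (2010).
\bibitem{BDL} A. Bhangale, I. Dinur, I. Livni Navon, \emph{Cube vs.\ cube low degree test}, ITCS 2017.
\bibitem{BLR} M. Blum, M. Luby, R. Rubinfeld, \emph{Self-testing/correcting with applications to numerical problems}, J. Comput. System Sci. 47 (1993).
\bibitem{Cand} P. Candela, \emph{Notes on nilspaces: algebraic aspects}, Discrete Anal. 2017:15.
\bibitem{CGStor} P. Candela, D. Gonz\'alez-S\'anchez, B. Szegedy, \emph{On the inverse theorem for Gowers norms in abelian groups of bounded torsion}, arXiv:2311.13899.
\bibitem{CGSrank} P. Candela, D. Gonz\'alez-S\'anchez, B. Szegedy, \emph{The Jamneshan--Tao conjecture for finite abelian groups of bounded rank}, arXiv:2601.08810.
\bibitem{CGSall} P. Candela, D. Gonz\'alez-S\'anchez, B. Szegedy, \emph{A proof of the Jamneshan--Tao conjecture by embedding nilspaces in nilmanifolds}, arXiv:2611.17567.
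\bibitem{CS} P. Candela, B. Szegedy, \emph{Regularity and inverse theorems for uniformity norms on compact abelian groups and nilmanifolds}, J. Reine Angew. Math. 789 (2022).
\bibitem{Gow} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001).
\bibitem{GTU3} B. Green, T. Tao, \emph{An inverse theorem for the Gowers $U^3(G)$ norm}, Proc. Edinb. Math. Soc. 51 (2008).
\bibitem{GTorb} B. Green, T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).
\bibitem{GTZ} B. Green, T. Tao, T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).
\bibitem{IKW} R. Impagliazzo, V. Kabanets, A. Wigderson, \emph{New direct-product testers and 2-query PCPs}, SIAM J. Comput. 41 (2012).
\bibitem{JST} A. Jamneshan, O. Shalom, T. Tao, \emph{Polynomial towers and inverse Gowers theory for bounded-exponent groups}, arXiv:2601.00961.
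\bibitem{JT} A. Jamneshan, T. Tao, \emph{The inverse theorem for the $U^3$ Gowers uniformity norm on arbitrary finite abelian groups: Fourier-analytic and ergodic approaches}, Discrete Anal. 2023:11.
\bibitem{LengPer} J. Leng, \emph{Efficient equidistribution of periodic nilsequences and applications}, arXiv:2306.13820.
\bibitem{Leng} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.
\bibitem{LSS} J. Leng, A. Sah, M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.
\bibitem{ManPer} F. Manners, \emph{Periodic nilsequences and inverse theorems on cyclic groups}, arXiv:1404.7742.
\bibitem{Man} F. Manners, \emph{Quantitative bounds in the inverse theorem for the Gowers $U^{s+1}$-norms over cyclic groups}, arXiv:1811.00718.
\bibitem{ManCS} F. Manners, \emph{True complexity and iterated Cauchy--Schwarz}, arXiv:2109.05731.
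\bibitem{Mil4} L. Mili\'cevi\'c, \emph{General inverse theory for the $U^4$ norm}, arXiv:2601.01682.
\bibitem{Mil} L. Mili\'cevi\'c, \emph{A quasipolynomial inverse theorem for the $U^k(\mb{F}_p^n)$ norm in the high characteristic}, arXiv:2609.33733.
\bibitem{PP} S. Peluse, S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, arXiv:1903.02592.
\bibitem{RS} R. Raz, S. Safra, \emph{A sub-constant error-probability low-degree test, and a sub-constant error-probability PCP characterization of NP}, STOC 1997.
\bibitem{Sze} B. Szegedy, \emph{Gowers norms, regularization and limits of functions on abelian groups}, arXiv:1010.6211.
\bibitem{TV} T. Tao, V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.
\bibitem{TZ} T. Tao, T. Ziegler, \emph{The inverse conjecture for the Gowers norm over finite fields in low characteristic}, Ann. Comb. 16 (2012).
\end{thebibliography}

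\end{document}
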